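# A 1.8-approximation for Nash social welfare with submodular valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time 1.8-approximation for Nash social welfare with arbitrary monotone submodular valuations, using only value queries. The best previous ratio was $3.56+\varepsilon$, and every ratio below $e/(e-1)\approx1.582$ is NP-hard. The algorithm assigns each agent a target and a single submodular score that treats large and small items together. We prove that any fractional allocation in which all scores are at least one can be rounded so that every agent receives a $0.557$ fraction of her target in geometric mean. We then find suitable targets by combining an auction with gradient ascent.

## 1. Introduction

There are $n$ agents and $m$ indivisible items. Agent $i$ has a monotone submodular valuation $v_i:2^{[m]}\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$, given by a value oracle. The Nash social welfare (NSW) problem asks for disjoint bundles $S_1,\dots,S_n$ maximizing $\big(\prod_i v_i(S_i)\big)^{1/n}$. Let $\mathrm{OPT}$ denote the maximum.

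**Previous work.** Li and Vondrák [16] estimated $\mathrm{OPT}$ within a factor $e^3/(e-1)^2\approx6.8$, without finding an allocation. Their result covers coverage functions, sums of matroid rank functions and certain matching-based valuations. They asked whether all submodular valuations admit a constant factor.

Garg, Husić and Végh [14] gave a constant factor for Rado valuations. For general submodular valuations the ratio has developed as follows.

| Reference | Ratio |
|---|---|
| Garg, Kulkarni, Kulkarni [15] | $O(n\log n)$ |
| Li, Vondrák [17] | $380$ |
| Garg, Husić, Li, Végh, Vondrák [13] | $4+\varepsilon$ |
| Bei, Feng, Hu, Li, Zhang [4] | $3.56+\varepsilon$ |
| **This paper** | $\mathbf{1.8}$ |
| NP-hardness [15] | below $e/(e-1)\approx1.582$ |

The algorithm of [4] builds on [11] and also allows unequal agent weights. For additive valuations the ratio $e^{1/e}+\varepsilon\approx1.445$ of [3] was recently improved in [18]. See [7] for a current account of the area.

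**Our result.** We compare our allocation with the configuration LP. This LP chooses for each agent a distribution $\lambda_i$ on bundles of positive value:
$$
\Lambda=\max\Big\{\sum_{i,S}\lambda_{i,S}\ln v_i(S)\;:\;\sum_i\sum_{S\ni j}\lambda_{i,S}\le1\ \text{ for all }j\Big\}.
$$
Clearly $e^{\Lambda/n}\ge\mathrm{OPT}$. The algorithm never solves this LP.

**Theorem 1.** *There is a randomized algorithm that uses value queries, runs in time polynomial in $n$, $m$ and the bit length of the values, and with high probability returns an allocation with*
$$
\Big(\prod_i v_i(S_i)\Big)^{1/n}\ \ge\ \frac{e^{\Lambda/n}}{1.8}\ \ge\ \frac{\mathrm{OPT}}{1.8}.
$$

The upper and lower bounds on approximability now differ by a factor less than $1.14$, compared with $2.25$ before. The bound on the integrality gap of the configuration LP, for equal weights, improves from $3.45$ [4] to $1.8$. We do not reach $e/(e-1)$, and we do not treat unequal weights.

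**Approach.** Earlier constant-factor algorithms give each agent one large item through a matching and account for the other items separately. This separation loses a constant factor in addition to the unavoidable $1-1/e$.

We instead give each agent a *target* and a *score*. In the score, small items contribute through the multilinear extension. Items worth at least the target contribute linearly, and intermediate items interpolate between the two. One inequality, "score at least one", then both certifies value and prevents the agent from ending up empty-handed. Since each agent has only one constraint, it can be preserved while the fractional allocation is reduced to a forest. On a forest, every agent can be given whatever distribution of bundles suits her, subject to her marginals.

We use several known ideas:

- Cycle cancellation for multilinear extensions is due to Chekuri, Kulkarni, Mehta and Vondrák [8], who obtained a 5-approximation for NSW from it.
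- We also use pipage rounding [1, 6] and marginal-preserving sampling on a forest, as in [2].
- The auction is inspired by spending-restricted markets [9] (see also [10]) and by the assignment auction [5].
- The ascent direction comes from the non-oblivious potential of [12, 19], and we analyze it by the regret argument of [20].

The new ingredients are the score, its rounding theorem, and the reduction of NSW to that theorem.

## 2. Preliminaries

Throughout,
$$
\rho=1-1/e,\qquad \theta=0.557,\qquad L=\ln(1/\theta)=0.58519\ldots
$$
These constants satisfy
$$
\frac1{e\rho}=\frac1{e-1}<L<\ln1.8-0.002. \tag{1}
$$

We assume there is a matching that gives every agent an item of positive value. Otherwise $\mathrm{OPT}=0$ and the LP is infeasible. The set of fractional allocations is
$$
P=\Big\{x\in\mathbb R_{\ge0}^{n\times m}:\sum_i x_{ij}\le1\text{ for all }j\Big\}.
$$
We write $x_i$ for row $i$ of $x$, $\circ$ for the coordinatewise product, and $v(j)$ for $v(\{j\})$.

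The multilinear extension of a set function $f$ is $F(y)=\mathbb E f(R)$, where $R$ contains each $j$ independently with probability $y_j$. Let $F_i$ be the extension of $v_i$. For monotone submodular $f$ with $f(\emptyset)=0$ we use three standard facts.

- **(F1)** $F$ is affine in each coordinate, $0\le\partial_jF\le f(j)$, and $\partial_j\partial_kF\le0$.
- **(F2)** Let $w=\alpha e_j-\alpha'e_k$ with $j\ne k$ and $\alpha\alpha'\ge0$. If $y,y+w\in[0,1]^m$, then $F(y+w)\ge F(y)+\nabla F(y)\cdot w$.
- **(F3)** For every set $O$, $\;f(O)\le F(y)+\nabla F(y)\cdot\mathbf 1_O$.

For (F2), the difference between the two sides is $-\alpha\alpha'\partial_j\partial_kF(y)\ge0$. For (F3), take expectations in $f(O)\le f(R)+\sum_{j\in O}\big(f(R+j)-f(R-j)\big)$.

We describe the algorithm using real arithmetic and account explicitly for sampling errors. Every quantity we estimate is the mean of an efficiently samplable variable in $[0,3m]$. Polynomially many samples therefore give any inverse-polynomial additive accuracy, with exponentially small failure probability.

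## 3. The score

Fix one agent, with valuation $v$, multilinear extension $F$, and a target $h>0$. Her *satisfaction* with a bundle is
$$
u(S)=\min\{1,v(S)/h\}.
$$
Define
$$
s(\beta)=\begin{cases}1&0\le\beta\le\theta,\\ \ln(1/\beta)/L&\theta\le\beta\le1,\end{cases}
\qquad \beta_j=u(\{j\}),\qquad s_j=s(\beta_j).
$$
The *score* of $y\in[0,1]^m$ is
$$
G(y)=\sum_j(1-s_j)\beta_j\,y_j+\frac{F(s\circ y)}{\rho h}. \tag{2}
$$
The factor $1/\rho$ will offset the loss incurred in optimizing the second term. The linear term incurs no such loss.

Let $g(S)=G(\mathbf 1_S)$. We have $F(s\circ\mathbf 1_S)=\mathbb E\,v(S\cap R)$, where $R$ is sampled with probabilities $s$. Hence $g$ is monotone and submodular, and $G$ is its multilinear extension.

An item with $v(j)\ge h$ has $\beta_j=1$ and $s_j=0$, so it contributes exactly $y_j$ to $G(y)$. For every item, $g(j)=\sigma(\beta_j)$, where
$$
\sigma(\beta)=\beta\Big(1+\frac{s(\beta)}{e-1}\Big)\le\beta\big(1+\ln(1/\beta)\big)\le1. \tag{3}
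$$
The first inequality follows from (1) and $s(\beta)\le\ln(1/\beta)/L$. Note that $\sigma(\beta)=1$ only when $\beta=1$.

**Lemma 2 (continuity).** *Let $\delta\ge0$, and let $G'$ be the score for the target $e^\delta h$. Then $G'(y)\ge e^{-\delta}G(y)-2m\delta$.*

*Proof.* We have $e^{-\delta}\beta_j\le\beta'_j\le\beta_j$, and hence $s_j\le s'_j\le s_j+\delta/L\le s_j+2\delta$. Thus $F(s'\circ y)\ge F(s\circ y)$ and $(1-s'_j)\beta'_j\ge e^{-\delta}(1-s_j)\beta_j-2\delta$. Substitute these bounds in (2). ∎

The main property of the score is Lemma 4. It needs three elementary inequalities.

**Lemma 3.** *Let $0<d<\theta$ and $\kappa=\ln(\theta/d)/(\rho-d)$. Then*
$$
\text{(a) }\ \kappa d\le L,\qquad
\text{(b) }\ \ln\Big(1+\frac\theta d\Big)\ge\kappa\theta,\qquad
\text{(c) }\ \ln\Big(1+\frac3{4d}\Big)\ge\kappa\rho.
$$

*Proof.* (a) The claim is equivalent to $d\ln(1/d)\le\rho L$. This follows from $d\ln(1/d)\le1/e$ and (1).

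(b) Put $z=d/\theta\in(0,1)$. The claim is $(\rho/\theta-z)\ln(1+1/z)+\ln z\ge0$. Let $c=0.1348$, so that $\rho/\theta>1+c$. It suffices to show that
$$
\psi(z)=(1+c-z)\ln(1+z)+(z-c)\ln z
$$
is positive on $(0,1)$. The function $\psi$ is convex there, because
$$
\psi''(z)=\frac{1-z}{z(1+z)^2}+c\Big(\frac1{z^2}-\frac1{(1+z)^2}\Big)>0.
$$
Using $\ln0.45\approx-0.798508$ and $\ln1.45\approx0.371564$, we get $\psi(0.45)>0.0027$ and $0<\psi'(0.45)<0.003$. So the tangent at $0.45$ is positive on $[0,1]$, and hence so is $\psi$.

(c) The claim is equivalent to
$$
\Big(1-\frac d\rho\Big)\ln\Big(d+\frac34\Big)+\frac{d\ln d}\rho\ge-L.
$$
If $d\ge1/4$, the first term is nonnegative and the second is at least $-1/(e\rho)>-L$.

If $d<1/4$, then $\ln(d+3/4)<0$, so the first term is at least $\ln(d+3/4)$. By concavity,
$$
\ln(d+3/4)\ge(1-4d)\ln(3/4)\ge\ln(3/4)+1.15\,d.
$$
The minimum of $1.15\,d+(d\ln d)/\rho$ over $d>0$ is $-e^{-1-1.15\rho}/\rho>-0.282$. Since $\ln(3/4)>-0.288$, the left side exceeds $-0.57>-L$. ∎

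**Lemma 4 (one fractional item).** *Let $j\notin T$ and $\tau\in[0,1]$, and suppose $(1-\tau)g(T)+\tau g(T+j)\ge1$. Then, with the convention $0\cdot\ln0=0$,*
$$
(1-\tau)\ln u(T)+\tau\ln u(T+j)\ge\ln\theta.
$$

*Proof.* Scale so that $h=1$, and put $d=v(T)$. If $d\ge\theta$ there is nothing to prove, so assume $d<\theta$. Every item $k\in T$ then has $s_k=1$, and so $g(T)=d/\rho$.

Write $\beta=\beta_j$, $s=s_j$ and $\mu=v(T+j)-d$. Then
$$
\Delta:=g(T+j)-g(T)=(1-s)\beta+s\mu/\rho\le\sigma(\beta)\le1,
$$
and the hypothesis reads $\tau\rho\Delta\ge\rho-d$.

If $d=0$, then $\tau=\Delta=1$. This forces $\beta=1$, and the claim holds. So assume $d>0$, and take $\kappa$ as in Lemma 3. It suffices to prove
$$
\ln\frac{u(T+j)}d\ge\kappa\rho\Delta. \tag{4}
$$
Indeed, (4) bounds the left side of the lemma from below by
$$
\ln d+\tau\kappa\rho\Delta\ge\ln d+\kappa(\rho-d)=\ln\theta.
$$

*Case 1: $d+\mu\ge1$.* Here $u(T+j)=1$. By Lemma 3(a),
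$$
\kappa\rho\Delta\le\kappa\rho=\ln(\theta/d)+\kappa d\le\ln(1/d).
$$

In the remaining cases $d+\mu<1$. Then $\beta=v(j)$, and monotonicity and submodularity give $\beta-d\le\mu\le\beta$. Inequality (4) becomes
$$
\ln(1+\mu/d)\ge\kappa\big(\rho(1-s)\beta+s\mu\big). \tag{5}
$$
The left side is concave in $\mu$ and the right side is affine. So it suffices to check the endpoints of an interval containing $\mu$.

*Case 2: $\beta\le\theta$.* Here $s=1$ and $\mu\in[0,\theta]$. At $\mu=0$, (5) is an equality. At $\mu=\theta$ it is Lemma 3(b).

*Case 3: $\beta>\theta$.* At $\mu=\beta-d$, by (3) and Lemma 3(a), the right side of (5) is
$$
\kappa(\rho\sigma(\beta)-sd)\le\kappa(\rho-d)+(1-s)\kappa d\le\ln(\theta/d)+(1-s)L=\ln(\beta/d).
$$
This is the left side of (5).

At $\mu=\beta$ we must show
$$
\ln(1+\beta/d)\ge\kappa\rho\sigma(\beta). \tag{6}
$$
For $\beta\ge3/4$ this follows from Lemma 3(c) and $\sigma\le1$.

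For $\beta\in[\theta,3/4]$, let $\chi$ be the affine function with $\chi(\theta)=\theta$ and $\chi(3/4)=\rho$. Its slope exceeds $0.38$. The function $\rho\sigma$ is concave on $[\theta,1]$. At $\theta$ it has value $\theta$ and right derivative $1-1/(eL)<0.38$. Hence $\rho\sigma(\beta)\le\chi(\beta)$. On the other hand, Lemma 3(b), Lemma 3(c) and concavity give $\ln(1+\beta/d)\ge\kappa\chi(\beta)$. This proves (6). ∎

## 4. The rounding theorem

Now give every agent $i$ a target $h_i>0$, with satisfaction $u_i$ and score $G_i$.

**Theorem 5.** *Let $y\in P$ satisfy $G_i(y_i)\ge1$ for all $i$. There is a random allocation with $S_i\subseteq\{j:y_{ij}>0\}$ and*
$$
\mathbb E\ln u_i(S_i)\ge\ln\theta\qquad\text{for every agent }i.
$$
*Moreover, for $\gamma\in(0,1]$, an allocation in this support with $\sum_i\ln u_i(S_i)\ge-(1+\gamma)nL$ can be found with high probability in time polynomial in the input size and $1/\gamma$.*

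*Proof.* We first assume that derivatives are known exactly.

**Step 1: cancel cycles, following [8].** Consider the bipartite graph of pairs $ij$ with $y_{ij}>0$. Let $p_{ij}=\partial_jG_i(y_i)$ at the current point. If an edge has $p_{ij}=0$, set $y_{ij}=0$. This changes no score.

Otherwise, take a cycle $i_1,j_1,i_2,j_2,\dots,i_q,j_q$, with indices modulo $q$. For each $l$, transfer an amount $\alpha_l$ of item $j_l$ from $i_{l+1}$ to $i_l$. Choose positive amounts satisfying
$$
p_{i_lj_l}\alpha_l=p_{i_lj_{l-1}}\alpha_{l-1}\qquad(l=2,\dots,q).
$$
The first-order change of every score except that of $i_1$ is then zero. If the first-order change for $i_1$ is negative, negate all the $\alpha_l$. Scale the transfer until some edge vanishes.

Item totals are preserved, and by (F2) no score decreases. After at most $nm$ steps the support is a forest. We continue to call the resulting point $y$.

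**Step 2: a sampler for each agent.** Agent $i$ works on a private copy of $y_i$. While it has two fractional coordinates $j,k$, choose a nonzero direction $w=\alpha e_j-\alpha'e_k$, with $\alpha,\alpha'\ge0$, orthogonal to the current gradient of $G_i$. The line in this direction meets the unit cube in a segment. Move to a random endpoint of the segment, with probabilities that preserve the mean.

Each move makes another coordinate integral, and by (F2) it does not decrease the score. We end at a vector $\mathbf 1_T+\tau e_j$ of score at least one. Output $T+j$ with probability $\tau$, and $T$ otherwise.

The output $S_i$ satisfies $\Pr[j\in S_i]=y_{ij}$ for every item $j$. By Lemma 4 it also satisfies $\mathbb E\ln u_i(S_i)\ge\ln\theta$.

**Step 3: couple the samplers.** Root each tree at an agent, and run that agent's sampler. Then proceed downwards. Consider an item $j$ whose parent $i$ already has a bundle.

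- If $j\in S_i$, select no child of $j$.
- Otherwise select at most one child, choosing child $c$ with probability $y_{cj}/(1-y_{ij})$.

These probabilities sum to at most one, and overall each child $c$ is selected with probability $y_{cj}$. Now run the sampler of each child $c$, conditioned on $j\in S_c$ if $c$ was selected, and on $j\notin S_c$ otherwise.

By induction, every agent's run has its original, unconditioned law. The bundles are disjoint. This proves the first assertion.

**Implementation.** The conditioning is done by rejection sampling. Each of the two conditions is requested with exactly the probability with which it occurs. So the expected number of runs per agent is at most two.

To absorb sampling errors, first give each agent a fraction $\zeta=\gamma/(8n)$ of a new private item that adds $h_i$ to the value of any bundle. This raises her score by $\zeta$. In Steps 1 and 2, use strictly positive estimates of the derivatives, with error at most $\xi$.

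A move changes at most two coordinates of an agent, each by at most one. By (F2) it therefore lowers her score by at most $2\xi$. She takes part in at most $nm+m$ moves. With $\xi=\zeta/(2nm+2m)$, her score stays at least one whenever the estimates are accurate.

Call a trial *good* if no new item is allocated and all estimates in Step 1 and in the accepted runs are accurate. A trial is good with probability at least $1-\gamma/4$. Let $X=-\sum_i\ln u_i(S_i)$. Every summand is nonnegative, so applying Lemma 4 to each agent's run gives $\mathbb E[X\mathbf 1_{\rm good}]\le nL$.

By Markov's inequality, a trial is good and has $X\le(1+\gamma)nL$ with probability at least
$$
1-\frac\gamma4-\frac1{1+\gamma}\ge\frac\gamma4.
$$
Value queries let us check whether an allocation is as required. Repeating the trial proves the second assertion. ∎

## 5. Choosing targets by an auction

From now on,
$$
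\gamma=\frac{10^{-4}}n,\qquad\delta=\frac\gamma{2m+2}.
$$
The auction takes any $x\in P$. It produces targets, and a fractional allocation $y$ in which every score is close to one.

Let $a_{ij}$ be $\ln v_i(j)$ rounded down to a multiple of $\delta$, with $a_{ij}=-\infty$ if $v_i(j)=0$. Targets have the form $h_i=e^{\eta_i}$ with $\eta_i\in\delta\mathbb Z$.

Cut each item into $1/\gamma$ equal pieces. A piece of item $j$ has the following options:

- it may be held by an agent $i$, for a *payoff* of $a_{ij}-\eta_i$;
- it may lie in a common *pool*, for a payoff of $\delta$.

Its best payoff is $b_j=\max\{\delta,\max_i(a_{ij}-\eta_i)\}$.

Let $z_{ij}$ be the fraction of $j$ held by $i$, and let $r_j=1-\sum_iz_{ij}$ be the fraction in the pool. The pool is shared according to $x$, so we define
$$
y_{ij}=z_{ij}+r_jx_{ij}.
$$
Then $y\in P$. We maintain two invariants.

- **(I1)** A piece of $j$ in the pool has payoff $b_j$. A piece of $j$ held by an agent has payoff at least $b_j-\delta$.
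- **(I2)** $G_i(y_i)\ge1$ for every $i$.

Since $b_j\ge\delta$, (I1) implies $v_i(j)\ge h_i$ whenever $z_{ij}>0$. Such items enter the score linearly, so
$$
G_i(y_i)=\sum_jz_{ij}+G_i(r\circ x_i). \tag{7}
$$

**Initialization.** Among matchings that cover all agents, find one of maximum weight for the weights $a_{ij}$. The Hungarian method also gives dual values $\eta'_i,\pi_j\in\delta\mathbb Z$ such that:

- $\eta'_i+\pi_j\ge a_{ij}$, with equality on the matching;
- $\pi_j\ge0$, with equality for unmatched items.

Their magnitudes are polynomial in the input size. Set $\eta_i=\eta'_i-\delta$. Give each matched item entirely to its agent, and put all other items in the pool. Every piece is then at a best option, and both invariants hold.

**Step.** Estimate all scores within $\gamma$. Stop if all estimates are below $1+2\gamma$. Otherwise choose an agent $i$ whose estimate is at least $1+2\gamma$.

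- If $i$ holds a piece that is not at a best option, move that piece to a best option.
- Otherwise increase $\eta_i$ by $\delta$.

**Lemma 6.** *If the estimates are accurate, the auction stops after polynomially many steps. At termination, (I1) holds and $1\le G_i(y_i)\le1+3\gamma$ for every $i$.*

*Proof.* The chosen agent has score at least $1+\gamma$. Moving a piece preserves (I1). By (7), it lowers her score by at most $\gamma$ and lowers no other score.

When $\eta_i$ is raised, all pieces held by $i$ were at a best option, and no $b_j$ increases. So (I1) is preserved. The other scores are unchanged. By Lemma 2, her new score is at least $(1-\delta)(1+\gamma)-2m\delta\ge1$.

We have $G_i(y_i)\le\sum_j\sigma(\beta_{ij})\le2m\max_jv_i(j)/h_i$. Hence $\eta_i$ is raised only while $h_i\le2m\max_jv_i(j)$, and the number of raises is polynomial. Between consecutive raises, each of the $m/\gamma$ pieces moves at most once. The stopping rule gives the upper bound on the scores. ∎

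At termination, define
$$
J=\{j:b_j>\delta\},\qquad B=\sum_i\eta_i+\sum_{j\in J}b_j.
$$
By (I1), $r_j=0$ for every $j\in J$. The term $b_j$ records value in excess of the targets, which Theorem 5 ignores. The next lemma recovers this value after rounding.

**Lemma 7.** *From the outcome of the auction we can find, in polynomial time and with high probability, an allocation $A$ with*
$$
\sum_i\ln v_i(A_i)\ge B-n(L+2\gamma).
$$

*Proof.* Let $H$ be the bipartite graph of pairs $ij$ with $j\in J$ and $z_{ij}>0$. For $J'\subseteq J$ with neighbourhood $N(J')$, equation (7) and Lemma 6 give
$$
|J'|=\sum_{j\in J'}\sum_iz_{ij}\le(1+3\gamma)|N(J')|<|N(J')|+1.
$$
By Hall's theorem, $H$ has a matching that covers $J$.

Apply Theorem 5 to $y$, obtaining bundles $S_i$. Since $y_{ij}=z_{ij}$ for $j\in J$, every item of $S_i\cap J$ is adjacent to $i$ in $H$. Match each agent with $S_i\cap J\ne\emptyset$ to one such item. Extend this matching to a maximum matching of $H$ by augmenting paths. The result covers $J$, and every previously matched agent remains matched.

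An unmatched agent keeps $A_i=S_i$, which is disjoint from $J$. She has
$$
\ln v_i(A_i)\ge\eta_i+\ln u_i(S_i).
$$
An agent matched to $j$ receives $A_i=\{j\}$. By (I1) and $u_i\le1$,
$$
\ln v_i(A_i)\ge a_{ij}\ge\eta_i+b_j-\delta\ge\eta_i+b_j-\delta+\ln u_i(S_i).
$$
The bundles $A_i$ are disjoint. Summing gives
$$
\sum_i\ln v_i(A_i)\ge B-n\delta-(1+\gamma)nL\ge B-n(L+2\gamma).\qquad∎
$$

## 6. Finding a good input for the auction

It remains to find an $x$ for which $B$ is nearly as large as $\Lambda$. Fix an optimal solution $\lambda$ of the configuration LP. Let $o\in P$ be its vector of marginals, $o_{ij}=\sum_{S\ni j}\lambda_{i,S}$.

Given $x$ and the outcome of the auction on $x$, define
$$
D_{ij}=r_j\Big[(1-s_{ij})\beta_{ij}+\frac{s_{ij}}{\rho h_i}\int_0^1e^{t-1}\,(\partial_jF_i)(t\,s_i\circ r\circ x_i)\,dt\Big].
$$
The function $e^{t-1}/\rho$ is a probability density on $[0,1]$. Also, $v_i(j)/h_i=\beta_{ij}$ whenever $s_{ij}>0$. Hence $D_{ij}$ is the mean of an efficiently samplable variable in $[0,1]$.

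The next lemma says that if $B$ is too small, then $D$ points towards $o$.

**Lemma 8.** $\ \Lambda\le B+4n\gamma+D\cdot(o-x)$.

*Proof.* Fix an agent and a bundle $O$ of positive value, and temporarily omit the agent index. Put
$$
\ell_j=r_j(1-s_j)\beta_j,\qquad \bar F(w)=F(s\circ r\circ w)/h,\qquad f(S)=\bar F(\mathbf 1_S).
$$
Then $f$ is monotone submodular with multilinear extension $\bar F$, and
$$
G(r\circ x)=\ell\cdot x+\frac{\bar F(x)}\rho,\qquad
D=\ell+\frac1\rho\int_0^1e^{t-1}\nabla\bar F(tx)\,dt.
$$
By (F3),
$$
\nabla\bar F(tx)\cdot(\mathbf 1_O-x)\ge f(O)-\bar F(tx)-\frac d{dt}\bar F(tx).
$$
Multiply by $e^{t-1}/\rho$ and integrate. The last two terms then form the derivative of $-e^{t-1}\bar F(tx)/\rho$, so they integrate to $-\bar F(x)/\rho$. Adding $\ell\cdot(\mathbf 1_O-x)$ to both sides and rearranging gives
$$
f(O)+\ell\cdot\mathbf 1_O\le G(r\circ x)+D\cdot(\mathbf 1_O-x). \tag{8}
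$$

We next bound $v(O)$. For $j\notin J$ we have $v(j)\le e^{2\delta}h$, and hence $v(j)/h\le e^{2\delta}\beta_j$. Let $R$ contain each $j$ independently with probability $s_jr_j$. By monotonicity and subadditivity,
$$
v(O\setminus J)\le v(O\cap R)+\sum_{j\in O\setminus(J\cup R)}v(j).
$$
Take expectations, and use $(1-s_jr_j)\beta_j\le1-r_j+\ell_j$. This gives
$$
\frac{v(O\setminus J)}h\le f(O)+e^{2\delta}\sum_{j\in O\setminus J}(1-r_j+\ell_j).
$$

For $j\in J$ we have $v(j)/h\le e^{b_j+\delta}$ and $1-r_j+\ell_j=1$. Write $b(O)=\sum_{j\in O\cap J}b_j$. All $b_j$ are positive, so subadditivity gives
$$
\frac{v(O)}h\le e^{b(O)+2\delta}\Big(f(O)+\sum_{j\in O}(1-r_j+\ell_j)\Big).
$$
Take logarithms, apply $\ln C\le C-1$ to the last factor, and use (8). Restoring the agent index,
$$
\ln v_i(O)\le\eta_i+b(O)+2\delta-1+\sum_{j\in O}(1-r_j)+G_i(r\circ x_i)+D_i\cdot(\mathbf 1_O-x_i).
$$
Average over $O\sim\lambda_i$ and sum over $i$. Since $\sum_io_{ij}\le1$,
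$$
\Lambda\le B+2n\delta-n+\sum_j(1-r_j)+\sum_iG_i(r\circ x_i)+D\cdot(o-x).
$$
By (7), the two sums together equal $\sum_iG_i(y_i)$, which is at most $n(1+3\gamma)$ by Lemma 6. Since $2\delta\le\gamma$, the lemma follows. ∎

**The algorithm.** Set $\omega=\gamma/m$, $K=\lceil m^2/\gamma^2\rceil$ and $x^1=0$. For $k=1,\dots,K$:

1. Run the auction on $x^k$, and let $B^k$ be the resulting value of $B$.
2. Compute $\hat D^k\in[0,1]^{n\times m}$, an estimate of the corresponding $D^k$ with error at most $\gamma/(2m)$ in each coordinate.
3. Let $x^{k+1}$ be the Euclidean projection of $x^k+\omega\hat D^k$ onto $P$.

Finally, apply Lemma 7 to the auction outcome with the largest $B^k$.

*Proof of Theorem 1.* The polytope $P$ is a product of simplices, so the projection takes polynomial time. With high probability all estimates in the loop are accurate, and we assume this. Lemmas 6 and 7 then give a polynomial bound on the running time, and we abort if it is exceeded.

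Projection does not increase the distance to $o\in P$. Therefore
$$
\|x^{k+1}-o\|_2^2\le\|x^k-o\|_2^2-2\omega\,\hat D^k\cdot(o-x^k)+\omega^2nm.
$$
Summing over $k$ and using $\|o\|_2^2\le m$,
$$
\frac1K\sum_k\hat D^k\cdot(o-x^k)\le\frac m{2\omega K}+\frac{\omega nm}2\le n\gamma.
$$
Since $\|o-x^k\|_1\le2m$, replacing $\hat D^k$ by $D^k$ changes each term by at most $\gamma$. Hence some $k$ has $D^k\cdot(o-x^k)\le2n\gamma$.

By Lemma 8, $\max_kB^k\ge\Lambda-6n\gamma$. By Lemma 7, with high probability the returned allocation satisfies
$$
\frac1n\sum_i\ln v_i(A_i)\ge\frac\Lambda n-L-8\gamma\ge\frac\Lambda n-\ln1.8.
$$
The last step uses (1) and $8\gamma<0.002$. ∎

## 7. Limits of the method

The constant $\theta=0.557$ in Theorem 5 cannot be replaced by anything larger than $e^{-1/(e-1)}\approx0.5588$.

To see this, take additive valuations and unit targets. Give each agent a private item of value $1/e$, which contributes $1/(e-1)$ to her score. Add $\lceil n(1-1/(e-1))\rceil$ common items of value one, shared uniformly. Every score is then at least one. In any integral allocation, at least a $1/(e-1)-o(1)$ fraction of the agents receive no common item, and so have satisfaction at most $1/e$.

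A ratio substantially below $1.79$ therefore needs more information about the fractional allocation than its scores. Whether $e/(e-1)+\varepsilon$ is achievable remains open.
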